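\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\def \le {\leqslant}
\def \ge {\geqslant}
\def \eps {\varepsilon}

\begin{document}

\begin{Large}
\centerline{\bf A counterexample to the snail lemma}
\centerline{\bf for endomorphisms of projective space}
\end{Large}
\vskip+1.0cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
We show that a holomorphic endomorphism of $\mathbb{P}^k$, $k\ge 9$, can have an invariant Fatou component attracted to a fixed point whose multipliers lie on the unit circle and are multiplicatively independent.

\section{Introduction}

Let $F$ be a holomorphic endomorphism of the complex projective space $\mathbb{P}^k$ of degree at least two. Its Fatou set is the largest open set on which the iterates $F^t$ form a normal family. Suppose that a component ${\cal U}$ of this set is invariant, $F({\cal U})={\cal U}$, and that all orbits in ${\cal U}$ tend to one fixed point. What can be said about the multipliers, that is, the eigenvalues of $DF$ at this point?

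For $k=1$ the answer is given by the snail lemma, which goes back to Fatou (see \cite{Mi}, \S 16): the multiplier $\lambda$ satisfies $|\lambda|<1$ or $\lambda=1$. This is a central step in the classification of periodic Fatou components. R. P\'erez-Marco \cite{PM} proved moreover that no non-trivial orbit converges to an irrationally neutral fixed point.

For $k=2$, M. Lyubich and H. Peters \cite{LP} described the limit sets of non-recurrent invariant components under a uniqueness assumption. For moderately dissipative H\'enon maps they showed that the limit is a fixed point with a multiplier equal to $1$. Germs with exactly one neutral multiplier are treated in \cite{LRT}. When all the multipliers are neutral, basins were constructed for maps tangent to the identity \cite{W} and for one-resonant and multi-resonant maps \cite{BZ,BRZ,BRS,R}. Each of these basins is produced by a multiplicative relation between the multipliers. Outside the holomorphic category, a single orbit converging to a non-resonant elliptic point of a Gevrey symplectic map was constructed in \cite{FMS}.

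Thus the natural analogue of the snail lemma would say that a neutral fixed point which attracts an invariant Fatou component has multiplicatively dependent multipliers. We show that this is false.

{\bf Theorem 1.}\,\,\,{\it Let $k\ge 9$, and let $\omega_t$ be positive numbers tending to zero. There is a polynomial map $F$ of $\mathbb{C}^k$ of degree $4$, with $F(0)=0$, which extends to a holomorphic endomorphism of $\mathbb{P}^k$ and has the following properties:

$\bullet$\,\, the eigenvalues of $DF(0)$ have modulus one and are multiplicatively independent;

$\bullet$\,\, $F$ has a Fatou component ${\cal U}$ such that $F({\cal U})={\cal U}$ and $F^t\to 0$ locally uniformly on ${\cal U}$;

$\bullet$\,\, on a non-empty open subset of ${\cal U}$ one has $\|F^t\|\ge\omega_t$ for all large $t$.}

{\bf Remark 1.} The map $F$ is formally linearizable at $0$. It is not holomorphically linearizable, since non-trivial orbits converge to $0$. So $0$ is a Cremer point. It lies on the boundary of ${\cal U}$, because $DF^t(0)\not\to0$.

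{\bf Remark 2.} No polynomial automorphism has these properties, since it would preserve volume. We do not claim that the dimension $9$ is optimal.

The map is explicit up to the choice of its coefficients. Split the coordinates of $\mathbb{C}^9$ into three {\it blocks} $(x_j,u_j,v_j)$, with $j$ taken modulo $3$. For a vector of multipliers $\alpha=(\lambda_j,\mu_j,\nu_j)_{j=0,1,2}$ define $F_\alpha$ by
\begin{equation}\label{map}
\begin{aligned}
x_j^+&=\lambda_j\big(x_j-\eta x_j^4+(a-x_j)u_{j-1}\big),\\
u_j^+&=\mu_j\big((1-x_j)u_j(1-u_j-\tfrac34v_j-20u_{j-1}-2v_{j+1})+u_j^4+v_{j-1}^4\big),\\
v_j^+&=\nu_j\big((1-x_j)v_j(1-v_j-20u_{j-1}-2v_{j+1})+c\,v_{j-1}^4\big).
\end{aligned}
\end{equation}
The non-zero constants $\eta,a,c$ are fixed in Section 2. The terms of degree $4$ have no common zero except the origin, so $F_\alpha$ extends holomorphically to $\mathbb{P}^9$. The matrix $DF_\alpha(0)$ is triangular after a reordering of the coordinates, and its eigenvalues are the entries of $\alpha$.

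The blocks work in turn. When the multipliers of block $j$ satisfy suitable resonances of high order, $u_j$ and $v_j$ decay like $1/t$, and $x_{j+1}$ is driven to a much smaller size. We then break one resonance by an amount $\eps$. At times of order $1/|\eps|$ this leaves in block $j+1$ a signal of order $|\eps|^3$. In suitable coordinates the signal is asymptotically the same for all the orbits under consideration. This allows a whole connected open set, containing a point together with its image, to pass to the next resonance. In the limit no resonance is left.

The outer layer of the proof is A. Khintchine's method for constructing singular vectors \cite{K}. One passes between intersecting rational subspaces while keeping an estimate at all large scales. We arrange the induction with nested balls as in \cite{Mo}, Section 2. The use of a resonant monomial as a parabolic coordinate is due to F. Bracci and D. Zaitsev \cite{BZ}. Following a perturbed parabolic orbit up to times of order $1/|\eps|$ is the idea of parabolic implosion; compare \cite{ABDPR}.

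Sections 2--4 contain the lemmas. The case $k=9$ is proved in Section 5, and the general case in Section 6.

We use the following notation. The unit circle is $\mathbb{T}$, the sup-norm is $\|\cdot\|$, and $[f]_m$ is the $m$-th Taylor coefficient of $f$ at zero. We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ for $A\ll B\ll A$. If $\Theta=\Theta(t)$ is a quantity evaluated along an orbit, then $\Theta^+=\Theta(t+1)$.

\section{Lemmas concerning Taylor coefficients and integrals}

The set of $\lambda\in\mathbb{T}$ such that
\begin{equation}\label{dio}
|\lambda^m-1|\ge (10m^2)^{-1}\quad\text{for all } m\ge1
\end{equation}
is closed and has positive measure. Let ${\cal D}$ be the support of the restriction of Lebesgue measure to this set. It is compact and has no isolated points.

Siegel's theorem \cite{S} says that for $\lambda\in{\cal D}$ the map $\lambda(x-x^4)$ is linearizable at zero. The radius of convergence and the bound for the linearizing series depend only on the constants in (\ref{dio}). After rescaling, we can therefore fix a small $\eta>0$ such that for every $\lambda\in{\cal D}$ there is a holomorphic function $\varphi=\varphi_\lambda=X+O(X^4)$ on $|X|<5$ with
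$$
\varphi(\lambda X)=\lambda\big(\varphi(X)-\eta\varphi(X)^4\big),\qquad |\varphi'-1|\le 1/10 .
$$
The function $1-\varphi$ has exactly one zero $\zeta$ in this disc, and $0.9<|\zeta|<1.2$.

If $\theta$ is holomorphic and zero-free in a disc centred at $0$, and $\theta(0)=1$, then the equation $\chi(\lambda X)=\theta(X)\chi(X)$, $\chi(0)=1$, has a unique solution, which is holomorphic and zero-free in the same disc. To see this, take logarithms and use (\ref{dio}). In particular we can define $\psi=\psi_\lambda$ on $|X|<0.9$ by
$$
\psi(\lambda X)=(1-\varphi(X))\psi(X),\qquad \psi(0)=1 .
$$
For $|a|\le1$ put
$$
g_\lambda(X)=\frac{a-\varphi(X)}{\varphi'(\lambda X)},\qquad
h_\lambda(X)=20+\lambda g_\lambda(X)\frac{\psi'(\lambda X)}{\psi(\lambda X)},\qquad
f_\lambda(X)=\frac1{\psi(\lambda X)} .
$$
On $|X|\le1/2$ all these functions are bounded uniformly in $\lambda\in{\cal D}$ and depend continuously on $\lambda$. Their $m$-th coefficients are $O(2^m)$. Also
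$$
[g_\lambda]_0=a,\qquad [g_\lambda]_1=-1,\qquad |[h_\lambda]_0-20|\le10|a|,\qquad [f_\lambda]_0=1 .
$$

{\bf Lemma 1.}\,\,\,{\it There is a countable dense set $\Lambda\subset{\cal D}$ such that for every $\lambda\in\Lambda$:

1) all Taylor coefficients of $\psi_\lambda$ and $\psi_\lambda^4$ are non-zero;

2) for every open arc ${\cal J}$ meeting ${\cal D}$ there are infinitely many $n\ge1$ with $\lambda^{-n}\in{\cal J}\cap\Lambda$.}

Proof. The recurrences
$$
(1-\lambda^{m-1})[\varphi]_m=\eta[\varphi^4]_m,\qquad (1-\lambda^m)[\psi]_m=[\varphi\psi]_m
$$
show that $[\psi]_m$ and $[\psi^4]_m$ are rational functions of $\lambda$ which are positive for $0<\lambda<1$. So 1) fails only on a countable set.

For measurable $A,B\subset\mathbb{T}$ the normalized measure of $\{\lambda\in B:\lambda^{-n}\in A\}$ tends to the product of the measures of $A$ and $B$. Hence for almost every $\lambda$ the sequence $\lambda^{-n}$ visits every non-empty set ${\cal J}\cap{\cal D}$ infinitely often. It follows that for almost every $\lambda$ all its non-zero powers have this property and avoid the countable set above. Take a countable dense set of such $\lambda$ in ${\cal D}$, and adjoin those of their non-zero powers which lie in ${\cal D}$. This proves Lemma 1.

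{\bf Lemma 2.}\,\,\,{\it Fix $\lambda\in\Lambda$ and an integer $l_0\ge0$. Let $q$ tend to infinity through the integers with $|\lambda^q-1|\le2\pi/q$, and put $b=q+l_0$. Then
$$
[\psi]_{b-n}/[\psi]_b\to0\quad\text{for every fixed } n>l_0 .
$$
Moreover, for large $q$ and all $m\ge0$ we have $|[\psi]_{b+m}/[\psi]_b|\le C4^m$, where $C$ depends only on $\lambda$ and $l_0$.}

Proof. Put $e_m=\prod_{l=1}^m(1-\lambda^l)^{-1}$ and $e(X)=\sum e_mX^m$. Then $e(\lambda X)=(1-X)e(X)$, so $e$ is holomorphic and zero-free in the unit disc. Since $(1-\varphi(X))/(1-X/\zeta)$ is zero-free for $|X|<5$, we have $\psi(X)=e(X/\zeta)\chi(X)$ with $\chi$ holomorphic for $|X|<5$. Comparing coefficients, we get
\begin{equation}\label{coef}
[\psi]_m=\zeta^{-m}e_m\,G(\lambda^m),\qquad
G(y)=\sum_{r\ge0}[\chi]_r\zeta^r\prod_{l=0}^{r-1}(1-y\lambda^{-l}).
\end{equation}
As $2|\zeta|<5$, the function $G$ is continuous on $\mathbb{T}$. So $G(\lambda^b)\to G(\lambda^{l_0})$, and this limit is non-zero by Lemma 1. For $n>l_0$ the product $e_{b-n}/e_b$ contains the factor $1-\lambda^q$. The first assertion follows.

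Next consider $\tilde e(X)=\sum_{m\ge0}(e_{q+m}/e_q)X^m$. It satisfies
$$
(1-X)\tilde e(X)-\lambda^q\tilde e(\lambda X)=1-\lambda^q,
$$
whence
$$
[\tilde e/e]_m=\frac{1-\lambda^q}{1-\lambda^{q+m}}\,\lambda^m\,[1/e]_m .
$$
If the fraction has modulus greater than $1$, then $|1-\lambda^m|\le4\pi/q$. In this case (\ref{dio}) gives $q\ll m^2$, and then the fraction is $O(m^4)$. So $\tilde e$ is bounded on $|X|\le1/2$ uniformly in $q$, and $e_{q+m}/e_q\ll2^m$. Since $|e_q/e_b|\le2^{l_0}$, the second assertion follows from (\ref{coef}). This proves Lemma 2.

For real $\eps$ and $t>0$ put
$$
I_\eps(t)=\int_0^tr^{-3/4}e^{i\eps r}\,dr .
$$
We have $\pm{\rm Im}\,I_{\pm1}(t)>0$, because $r^{-3/4}$ decreases. Also $I_{\pm1}(t)=I_{\pm1}(\infty)+O(t^{-3/4})$, where $I_{\pm1}(\infty)=e^{\pm i\pi/8}\int_0^\infty r^{-3/4}e^{-r}dr$. Powers of $I_\eps$ are defined by the principal logarithm. For $|\Gamma-20|\le1$ put
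$$
J_\pm(\Gamma)=I_{\pm1}(\infty)^{-\Gamma}\int_0^\infty I_{\pm1}(s)^{\Gamma}s^{-4}\,ds .
$$

{\bf Lemma 3.}\,\,\,{\it 1) There is $\beta\in(0,1)$ such that for $|\Gamma-20|\le\beta$ the numbers $J_\pm(\Gamma)$ are non-zero, and for every $\sigma\ne0$ one of the two signs gives $|\arg(\sigma J_\pm(\Gamma))|\le2\pi/3$.

2) Let $|\arg p|\le2\pi/3$, $q\notin\mathbb{R}$ and $|p|\ge100|q|$. For $\tau\ge0$ put
\begin{equation}\label{lm}
\ell(\tau)=1+q\tau,\qquad
\mathfrak{m}(\tau)=1+p\int_0^\tau\ell^{-3/4}=1+\frac{4p}{q}\big(\ell(\tau)^{1/4}-1\big).
\end{equation}
Then $|\mathfrak{m}|\ge1/2$, and the continuous argument of $\mathfrak{m}$ stays in $(-2\pi,2\pi)$.}

Proof. The function $I_1(s)^{20}$ is entire, vanishes to order $5$ at zero, and is bounded in the first quadrant. Turn the path of integration to the positive imaginary axis, where $I_1(s)/I_1(\infty)>0$. We see that $J_+(20)/i>0$. Hence $J_-(20)=\overline{J_+(20)}=-J_+(20)$, and 1) follows by continuity.

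Write $\mathfrak{m}-1=p\tau\int_0^1(1+q\tau s)^{-3/4}ds$. The argument of the last integral is always less than $3\pi/4$ in modulus. If $|q\tau|\le1/10$ it is less than $\pi/12$, so that $|\arg(\mathfrak{m}-1)|<3\pi/4$. If $|q\tau|\ge1/10$, then $|\ell^{1/4}-1|\ge1/50$ and $|\mathfrak{m}-1|\ge8$. In this range $\arg\mathfrak{m}$ is within $\pi/6$ of $\arg(\mathfrak{m}-1)$. Both cases give 2). This proves Lemma 3.

Let $\lambda\in\Lambda$, $b>n\ge1$ and $\tilde\lambda=\lambda^{-n}\in\Lambda$. With $\psi=\psi_\lambda$ and $d,m\ge1$ put
$$
R(Y)=\sum_{l\ge0}[g_{\tilde\lambda}]_l\frac{[\psi]_{b+n(l-1)}}{[\psi]_b}Y^l,\qquad
\Gamma(Y)=\sum_{l\ge0}[h_{\tilde\lambda}]_l\frac{[\psi]_{b+nl}}{[\psi]_b}Y^l,
$$
$$
S_{d,m}(Y)=\sum_{l\ge0}[f_{\tilde\lambda}]_l\frac{[\psi^4]_{4d+n(m+l)}}{([\psi]_d)^4}Y^l .
$$
These series converge for $|Y|<2^{-n-1}$. We call $(\lambda,b,n)$ a {\it link} if the following conditions hold in the disc $|Y|<16^{-n}$.

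(L1) The function $R$ has a unique zero $Y_*$, and $Y_*\neq0$.

(L2) There are a number $\kappa$ with $|\kappa-1|\le1/10$ and a holomorphic function $Z$ such that $Z'R=-\kappa Z$ and $\frac12|Y-Y_*|\le|Z(Y)|\le2|Y-Y_*|$.

(L3) $|\Gamma(Y)-20|\le\beta$.

(L4) $S_{d,m}(Y_*)\ne0$ for all $d,m\ge1$.

{\bf Lemma 4.}\,\,\,{\it One can fix $a\neq0$ with the following property. Let $\lambda\in\Lambda$ and $\xi,r>0$. Let ${\cal J}_1,{\cal J}_2$ be non-empty open arcs, the second of which meets ${\cal D}$. Then there is a link $(\lambda,b,n)$ with
$$
\lambda^{-b}\in{\cal J}_1,\qquad \lambda^{-n}\in{\cal J}_2,\qquad |Y_*|<r\xi^n .
$$}

Proof. Write $R=aR_1-R_2$, where $R_1,R_2$ do not depend on $a$. Here $R_1(0)=[\psi]_{b-n}/[\psi]_b\ne0$ and $R_2=Y+O(Y^2)$. The functions $S_{d,m}$ do not depend on $a$, and $S_{d,m}(0)\neq0$. As $\lambda,b,n,d,m$ vary, we get countably many numbers $R_2(y)/R_1(y)$ with $S_{d,m}(y)=0$ and $R_1(y)\neq0$. Fix $a$ different from all of them, with $0<|a|\le\beta/20$.

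Choose $l_0$ with $\lambda^{-l_0}\in{\cal J}_1$. Next choose a large $n>l_0$ with $\lambda^{-n}\in{\cal J}_2\cap\Lambda$, and finally a large $b$ as in Lemma 2. For $|y|\le2$ that lemma gives
$$
16^nR(16^{-n}y)=16^nR(0)-y+O(4^{-n}),\qquad 16^nR_2(16^{-n}y)=y(1+O(4^{-n})),
$$
$$
|\Gamma(16^{-n}y)-20|\le\beta/2+O(4^{-n}),
$$
with constants independent of $n$ and $b$. Moreover $R(0)\neq0$, and $R(0)\to0$ as $b\to\infty$. This yields (L1), (L3) and the bound for $Y_*$. It also yields (L2), with
$$
\kappa=-R'(Y_*),\qquad Z(Y)=(Y-Y_*)\exp\int_{Y_*}^Y\Big(-\frac{\kappa}{R(y)}-\frac1{y-Y_*}\Big)dy .
$$
Finally $aR_1(Y_*)=R_2(Y_*)\ne0$, so (L4) follows from the choice of $a$. This proves Lemma 4.

To a link we attach the numbers
$$
\Gamma_*=\Gamma(Y_*),\qquad \sigma_{d,m}=[\psi_{\tilde\lambda}]_m\,Y_*^m\,S_{d,m}(Y_*)\ne0 .
$$
For a fixed link and fixed $d$ we have $\sigma_{d,m}\ll(2^{n+1}|Y_*|)^m$, so
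\begin{equation}\label{sigma}
\sigma_{d,m}\to0\quad\text{as } m\to\infty .
\end{equation}
There are countably many links. We fix $c\in\mathbb{T}$ such that none of the numbers $c\,\sigma_{d,m}J_\pm(\Gamma_*)$ is real.

\section{Lemmas concerning averaging}

From now on $\alpha$ belongs to the compact set ${\cal A}=({\cal D}\times\mathbb{T}\times\mathbb{T})^3$. We write $\varphi_j,\psi_j,g_j,h_j,f_j$ for the functions associated with $\lambda_j$. Unless stated otherwise they are evaluated at $X_j$, where the coordinates $X_j,P_j,Q_j$ are defined by
$$
x_j=\varphi_j(X_j),\qquad u_j=\psi_j(X_j)P_j,\qquad v_j=\psi_j(X_j)Q_j .
$$
Put $w_j=|u_j|+|v_j|$ and $w=w_0+w_1+w_2$. If all $|X_j|\le10^{-2}$ and $w$ is small, Taylor's formula turns (\ref{map}) into
\begin{equation}\label{norm}
\begin{aligned}
X_j^+&=\lambda_j\big(X_j+u_{j-1}g_j+O(|u_{j-1}|^2)\big),\\
P_j^+&=\mu_j\Big(P_j\,e^{-u_j-\frac34v_j-u_{j-1}h_j-2v_{j+1}+O(w^2)}+v_{j-1}^4(f_j+O(w))\Big),\\
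Q_j^+&=\nu_j\Big(Q_j\,e^{-v_j-u_{j-1}h_j-2v_{j+1}+O(w^2)}+c\,v_{j-1}^4(f_j+O(w))\Big),
\end{aligned}
\end{equation}
uniformly in $\alpha\in{\cal A}$.

We say that block $j$ is {\it tuned with defect} $\eps\in\mathbb{R}$ if a link $(\lambda_j,b_j,n_j)$ and an integer $d_j\ge1$ are given, and
$$
\lambda_{j+1}=\lambda_j^{-n_j},\qquad \mu_j=\lambda_j^{-b_j}e^{i\eps},\qquad \nu_j=\lambda_j^{-d_j}.
$$
For a tuned block we put
$$
U_j=[\psi_j]_{b_j}X_j^{b_j}P_j,\qquad V_j=[\psi_j]_{d_j}X_j^{d_j}Q_j,\qquad Y_j=X_j^{n_j}X_{j+1},
$$
and we denote the point $Y_*$ of its link by $Y_{j*}$. The coordinate $X_j$ of a tuned block will always be bounded away from zero. Implied constants may depend on this lower bound, on the link and on $d_j$.

In the rest of this section block $j$ is tuned and $n=n_j$. Call a function $H(X_j,X_{j+1})$ {\it admissible} if $X_j^mH$ is holomorphic in the bidisc of radius $1/2$ for some $m$. Let $\langle H\rangle(Y_j)$ be the sum of those monomials of $H$ which are powers of $Y_j$. We have $u_j=U_jA$ and $v_j=V_jB$ with admissible functions $A(X_j)$, $B(X_j)$. The definitions give
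\begin{equation}\label{means}
\begin{gathered}
\langle A\rangle=\langle B\rangle=1,\qquad \langle AX_j^ng_{j+1}\rangle=R,\\
\langle Ah_{j+1}\rangle=\Gamma,\qquad \langle B^4X_j^{-nm}f_{j+1}\rangle=S_{d_j,m}.
\end{gathered}
\end{equation}
The symbol $\sum_s^t$ denotes summation over the times $r$ with $s\le r<t$.

{\bf Lemma 5.}\,\,\,{\it For every admissible $H$ and every sequence $\Theta$,
$$
\sum_s^t\Theta\big(H-\langle H\rangle\big)\ll\max_{[s,t]}|\Theta|+\sum_s^t\big(|\Theta^+-\Theta|+w|\Theta|\big).
$$}

Proof. Divide each monomial $X_j^lX_{j+1}^m$ of $H-\langle H\rangle$ by $\lambda_j^{l-nm}-1$. By (\ref{dio}) the result is an admissible function $G$. Since $X_l^+=\lambda_lX_l+O(w)$ for $l=j,j+1$, we have $H-\langle H\rangle=G^+-G+O(w)$. Summation by parts proves Lemma 5.

{\bf Lemma 6.}\,\,\,{\it Let $W$ and $\Phi$ be sequences on $[s,t]$. Put $L(r)=\exp\sum_s^rW$ and $N(r)=1+\sum_s^r\Phi$. Suppose that $\delta$ is small and that on $[s,t]$
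$$
W=O(\delta),\qquad WL=\Phi\,(1+O(\delta)),\qquad 1+\sum_s^r|\Phi|\ll|N(r)| .
$$
Then $W=(1+O(\delta))\Phi/N$ and $\sum_s^rW=\log N(r)+O(\delta)$, where the logarithm is continued step by step from $\log N(s)=0$.}

Proof. We have $L^+-L=WL(1+O(\delta))=\Phi(1+O(\delta))$. Summation gives $L=N(1+O(\delta))$. This proves Lemma 6.

{\bf Lemma 7.}\,\,\,{\it Put $L^\kappa(r)=\exp(\kappa\sum_s^rU_j)$. Suppose that on $[s,t]$
$$
w\ll\delta,\qquad U_j^+=U_j(1+O(\delta)),\qquad X_j(r)=\lambda_j^{r-s}X_j(s)+O(\delta),
$$
and that $\max_{[s,t]}|L^\kappa|+\sum_s^t|L^\kappa U_j|\ll|L^\kappa(t)|$. Then
$$
Z(Y_j(t))=Z(Y_j(s))/L^\kappa(t)+O(\delta).
$$}

Proof. Put $\hat X(r)=\lambda_j^{r-s}X_j(s)$ and $\hat Y=\hat X^nX_{j+1}=Y_j+O(\delta)$. Let $H=AX_j^ng_{j+1}$. By (\ref{norm}), $\hat Y^+-\hat Y=U_j(H(\hat X,X_{j+1})+O(\delta))$. Hence, by (L2), the increment of $L^\kappa Z(\hat Y)$ equals
$$
\Theta\big(H(\hat X,X_{j+1})-R(\hat Y)\big)+O(\delta|L^\kappa U_j|),\qquad\text{where } \Theta=L^\kappa U_jZ'(\hat Y).
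$$
Here $\Theta\ll\delta|L^\kappa|$ and $\Theta^+-\Theta\ll\delta|L^\kappa U_j|$. The proof of Lemma 5 applies with $\hat X$ in place of $X_j$. By (\ref{means}) it shows that the sum of the increments is $O(\delta|L^\kappa(t)|)$. This proves Lemma 7.

\section{Lemmas concerning two successive resonances}

The family (\ref{map}) is invariant under cyclic permutation of the blocks, so we may work with block $0$. Put
$$
E(s,t)=\sum_{s\le r<t}\Big(\log|1-v_0(r)-v_1(r)-v_2(r)|+\frac1r\Big).
$$
This quantity is needed only for Section 6.

{\bf Lemma 8.}\,\,\,{\it Let block $0$ be tuned with defect $\eps$. Fix $\xi>0$ and $M\ge1$, and let $\delta$ be small enough. Let $T\ge1/\delta$ be an integer with $|\eps|T\le\delta$. Suppose that at time $T$ an orbit satisfies $|X_0|\ge\xi$, $\max_l|X_l|\le10^{-3}$ and
\begin{equation}\label{hyp}
|TV_0-1|\le\delta,\quad |4TU_0-1|\le\delta,\quad |Y_0-Y_{0*}|\le\delta,\quad T(w_1+w_2)\le\delta .
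\end{equation}
Put $\delta_1=\sqrt\delta$. Then for $T\le s\le t$ with $|\eps|t\le M$ we have
\begin{equation}\label{a1}
V_0(t)=\frac{1+O(\delta_1)}{t},\quad U_0(t)=(1+O(\delta_1))\frac{I_\eps'(t)}{I_\eps(t)},\quad w_1(t)+w_2(t)\ll\frac{\delta T}{t^2},
\end{equation}
\begin{equation}\label{a2}
|X_l(t)|=|X_l(T)|+O(\delta_1),\quad Y_0(t)=Y_{0*}+O(\delta_1),\quad E(s,t)\ll\delta_1 .
\end{equation}
The product $\Pi(s,t)$ of the exponential factors in the equation (\ref{norm}) for $P_1$, or for $Q_1$, over the times $s\le r<t$ satisfies
\begin{equation}\label{a3}
\Pi(s,t)=\exp\Big(-\sum_s^tU_0\Gamma(Y_0)+O(\delta_1)\Big)\ll(s/t)^4 .
\end{equation}
The bound for $\delta$ and the implied constants depend only on the link, $d_0$, $\xi$ and $M$.

If $\eps=0$, then $tV_0\to1$, $4tU_0\to1$, $Y_0\to Y_{0*}$, all the $|X_l(t)|$ converge, and $E(s,t)\to0$ as $s,t\to\infty$. For fixed $T$ the convergence is uniform over the orbits in question.}

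Proof. We use induction on $t$. Assume that the following weaker bounds hold up to time $t$: the moduli of $V_0,U_0$ are within a factor $2$ of the moduli of their main terms in (\ref{a1}), and
$$
|X_0|\ge\xi/2,\qquad \max_l|X_l|\le10^{-2},\qquad w_1(r)+w_2(r)\le\delta_1T^{1/2}r^{-3/2}.
$$
We deduce (\ref{a1})--(\ref{a3}) up to time $t$. For small $\delta$, these and (\ref{norm}) imply the weaker bounds at time $t+1$.

In our range $|I_\eps(r)|\asymp r^{1/4}$, so $|U_0|\asymp|V_0|\asymp w\asymp1/r$. Therefore
$$
{\cal E}(s):=\frac1s+\sum_s^t(w^2+w_1+w_2+|\eps|w)\ll\delta_1 .
$$
By (\ref{norm}), $X_l(r)=\lambda_l^{r-s}X_l(s)+O({\cal E}(s))$ for $l=0,2$, and
$$
V_0^+=V_0e^{-v_0+O(w^2+w_1+w_2)},\qquad U_0^+=U_0e^{i\eps-u_0-\frac34v_0+O(w^2+w_1+w_2)}.
$$
By Lemma 5 and (\ref{means}), in sums starting at time $s$ we may replace $u_0$, $v_0$, $u_0h_1$ by $U_0$, $V_0$, $U_0\Gamma(Y_0)$, with an error $O({\cal E}(s))$.

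Apply Lemma 6 from time $T$ to $W=V_0$, with $\Phi=1/T$ and $N(r)=r/T$. We get the formula for $V_0$ and the relation $\sum_T^rV_0=\log(r/T)+O(\delta_1)$, which gives the bound for $E$. Now apply it to $W=U_0$, with
$$
\Phi(r)=\frac{r^{-3/4}e^{i\eps r}}{4T^{1/4}},\qquad N(r)=(1+O(\delta))\frac{I_\eps(r)}{4T^{1/4}} .
$$
We get the formula for $U_0$. We also get $|L^\kappa(r)|\asymp(r/T)^{{\rm Re}\,\kappa/4}$ in the notation of Lemma 7. That lemma gives the estimate for $Y_0$, and hence for $|X_1|=|Y_0||X_0|^{-n_0}$.

The equality in (\ref{a3}) follows from the replacement of $u_0h_1$. While $|\eps|r$ is less than a small absolute constant, $U_0$ is close to $1/(4r)$ in relative terms, and (L3) gives ${\rm Re}\,(U_0\Gamma(Y_0))\ge4/r$. The remaining times contribute $O(1)$ to the sum. So (\ref{a3}) holds. The corresponding product for block $2$ is $\exp(-2\sum_s^tV_0+O(1))\ll(s/t)^2$. The additive terms in (\ref{norm}) are $O(r^{-4})$ for both blocks. Hence
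$$
w_1(t)+w_2(t)\ll\frac{\delta}{T}\Big(\frac Tt\Big)^2+\sum_T^t\Big(\frac rt\Big)^2r^{-4}\ll\frac{\delta T}{t^2},
$$
which completes the induction.

Let $\eps=0$. Then ${\cal E}(s)\ll T/s$. Apply Lemma 6 from time $s$, with $\Phi=V_0(s)$ and then with $\Phi(r)=U_0(s)(1+V_0(s)(r-s))^{-3/4}$. Together with Lemma 7 this gives
$$
|tV_0(t)-1|+|4tU_0(t)-1|+|Y_0(t)-Y_{0*}|\ll T/s+(s/t)^{1/5},
$$
and $E(s,t)\ll|sV_0(s)-1|+T/s$. Take $s$ close to $\sqrt t$ in the first estimate. The moduli of $X_0$ and $X_2$ converge because ${\cal E}(s)\to0$, and then so does that of $X_1$. This proves Lemma 8.

Put $r_j=2^{-j}10^{-6}$ for $j\ge-1$. Let $j\ge0$. We call a compact set $K\subset\mathbb{C}^9$ {\it $j$-regular} for $\alpha$ if block $j$ is tuned with zero defect and, uniformly over the orbits starting in $K$,
$$
tV_j\to1,\quad 4tU_j\to1,\quad Y_j\to Y_{j*},\quad t(w_{j+1}+w_{j+2})\to0,\quad E(s,t)\to0,
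$$
and the $|X_l(t)|$ tend to limits $\xi_l$ with
$$
\xi_{j-1}<r_{j-1},\qquad 0<\xi_j<r_j,\qquad \xi_{j+1}<r_{j+1}.
$$
The $\xi_l$ are continuous functions on $K$, and $\xi_{j+1}=|Y_{j*}|\xi_j^{-n_j}>0$.

{\bf Corollary.}\,\,\,{\it Let $K$ be $j$-regular for $\alpha$, and let $T^*$ be large. Let $\tilde\alpha\to\alpha$ in ${\cal A}$ with $\lambda_j,\mu_j,\nu_j,\lambda_{j+1}$ unchanged. Then $K$ is eventually $j$-regular for $\tilde\alpha$. The quantities $|X_l(t)|$, $w(t)$, $E(s,t)$ for $\tilde\alpha$ tend to those for $\alpha$, uniformly on $K$ and in $t\ge s\ge T^*$.}

Indeed, given $\delta$, choose $T$ so that (\ref{hyp}) holds for $\alpha$ with $\delta/2$. Use continuity up to time $T$, and Lemma 8 afterwards.

For ${\bf m}\in\mathbb{Z}^9$ let $\alpha^{\bf m}$ be the corresponding monomial in the entries of $\alpha$.

{\bf Lemma 9.}\,\,\,{\it Let $K$ be $j$-regular for $\alpha$. Let ${\bf m}\in\mathbb{Z}^9$ have a non-zero entry in block $j+2$. Then there are $\rho>0$ and $T^*$ with the following property. Every neighbourhood of $\alpha$ in ${\cal A}$ contains a point $\alpha'$ such that $(\alpha')^{\bf m}\ne1$, the set $K$ is $(j+1)$-regular for $\alpha'$, and
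\begin{equation}\label{ctrl}
\rho<\|F_{\alpha'}^t(z)\|<200\,r_{j-1},\qquad |E(s,t)|<2^{-j}\qquad(z\in K,\ t\ge s\ge T^*).
\end{equation}}

Proof. We rename the blocks $j,j+1,j+2$ as $0,1,2$. All estimates below are uniform on $K$. Put $\rho=\frac15\min_K\xi_0$ and $\xi=\frac12\min_K\xi_1$. Choose $T^*$ so that for $t\ge s\ge T^*$ the inequalities
\begin{equation}\label{marg}
\max(|X_0|,|X_1|,|X_2|,w)<r_{j-1},\quad |X_0|>4\rho,\quad |X_1|>\xi,\quad |E(s,t)|<2^{-j-1}
\end{equation}
hold with a uniform margin.

{\it Step 1. Tuning block $1$.} First perturb the multipliers of block $2$ so that $\alpha^{\bf m}\ne1$. All later perturbations will be small enough to keep this inequality. By Lemma 4 choose a link $(\lambda_1,b_1,n_1)$ with $\lambda_1^{-b_1}$ close to $\mu_1$, with $\lambda_1^{-n_1}$ close to $\lambda_2$, and with
\begin{equation}\label{small}
|Y_{1*}|<r_{j+2}\,\xi^{n_1}.
\end{equation}
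Let $\sigma_{d,m}$ and $\Gamma_*$ refer to the link of block $0$. By (\ref{sigma}) we can choose $d_1$ with $\lambda_1^{-d_1}$ close to $\nu_1$ and $100|\sigma_{d_0,d_1}|\le|\sigma_{d_0,b_1}|$. Replace $\mu_1,\nu_1,\lambda_2$ by these three powers of $\lambda_1$. By the Corollary, $K$ is still $j$-regular and (\ref{marg}) still holds with a margin.

By Lemma 3 and the choice of $c$, there is a sign for which the numbers
$$
p=\sigma_{d_0,b_1}J_\pm(\Gamma_*),\qquad q=c\,\sigma_{d_0,d_1}J_\pm(\Gamma_*)
$$
satisfy the hypotheses of part 2) of that lemma. We obtain $\alpha'$ by replacing $\mu_0$ with $\mu_0e^{i\eps}$, where $\eps$ is small and has this sign. From now on constants may depend on the data of both tuned blocks.

{\it Step 2. Times of order $1/|\eps|$.} Fix a large $M$, put $t_1=\lfloor M/|\eps|\rfloor$, and let $\eps\to0$. For each $\delta$, regularity and continuity give a time $T$ at which (\ref{hyp}) holds for all small $\eps$. So we may apply Lemma 8 with $\delta\to0$, so slowly that $|\eps|T^3\le\delta$ and that up to time $T$ the orbits differ by $o(1)$ from those with $\eps=0$. In particular (\ref{marg}) holds up to time $t_1$, and $|X_l(t_1)|=\xi_l+o(1)$.

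Put $\tilde P=P_1X_0^{-n_0b_1}$ and $H=B^4X_0^{-n_0b_1}f_1$, where $v_0=V_0B$. As $\mu_1=\lambda_0^{n_0b_1}$, equations (\ref{norm}) give
$$
\tilde P(t_1)=\tilde\Pi(T,t_1)\tilde P(T)+\sum_{T\le r<t_1}\tilde\Pi(r+1,t_1)\big(V_0^4H+O(r^{-5})\big).
$$
Here $\tilde\Pi$ differs from $\Pi$ by a factor $\exp O(\sum w_2)$, so it also satisfies (\ref{a3}). The first term is $O(\delta T^3\eps^4)=o(|\eps|^3)$. For fixed small $\theta>0$, the times $r<\theta/|\eps|$ contribute $O(\theta|\eps|^3)$.

On the remaining times the sequence $\Theta=\tilde\Pi(r+1,t_1)V_0^4$ is $O(\eps^4)$, and its increments are $O(|\eps|^5)$. By Lemma 5 we may replace $H$ there by its mean $S_{d_0,b_1}(Y_0)$, with an error $O(\eps^4)$. On the same range (\ref{a1})--(\ref{a3}) give
$$
\Theta\,S_{d_0,b_1}(Y_0)=(1+o(1))\,I_\eps(r)^{\Gamma_*}I_\eps(t_1)^{-\Gamma_*}r^{-4}S_{d_0,b_1}(Y_{0*}).
$$
Recall that $U_1=[\psi_1]_{b_1}Y_0^{b_1}\tilde P$. Letting first $\eps\to0$ and then $\theta\to0$, we obtain
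$$
|\eps|^{-3}U_1(t_1)\to\sigma_{d_0,b_1}I_{\pm1}(M)^{-\Gamma_*}\int_0^MI_{\pm1}(s)^{\Gamma_*}s^{-4}ds=p+O(M^{-3/4}).
$$
The same computation for $Q_1$ gives the limit $q+O(M^{-3/4})$ for $|\eps|^{-3}V_1(t_1)$.

Put $\gamma=M^{-1/2}$. In the rest of the proof the implied constants do not depend on $M$ or $\eps$, and $\eps$ is small in terms of $M$. We have shown that at time $t_1$
\begin{equation}\label{init}
\begin{gathered}
U_1=|\eps|^3p\,(1+O(\gamma)),\qquad V_1=|\eps|^3q\,(1+O(\gamma)),\\
V_0=(1+O(\gamma))/t_1,\qquad |U_0|\asymp|\eps|M^{-3/4},\qquad w_2\le\gamma t_1^{-3/2}.
\end{gathered}
\end{equation}

{\it Step 3. Block $1$ takes over.} Put $\tau=|\eps|^3t$, and let $\ell,\mathfrak{m}$ be the functions (\ref{lm}). Since $q\notin\mathbb{R}$, Lemma 3 gives $|\ell|\asymp1+\tau$ and $|\mathfrak{m}|\asymp(1+\tau)^{1/4}$. We claim that for all $t\ge t_1$, up to factors $1+O(\gamma)$,
\begin{equation}\label{b1}
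\begin{gathered}
V_1=|\eps|^3\frac{\ell'}{\ell},\qquad U_1=|\eps|^3\frac{\mathfrak{m}'}{\mathfrak{m}},\qquad V_0=\frac1{t\ell},\\
|U_0|=|U_0(t_1)|\Big(\frac{t_1}t\Big)^{3/4}|\ell|^{-5/4},\qquad X_l=\lambda_l^{t-t_1}X_l(t_1)\quad(l=0,1),
\end{gathered}
\end{equation}
and that
\begin{equation}\label{b2}
w_2\ll\gamma t^{-3/2},\qquad |X_2|<100\,r_{j-1}.
\end{equation}
As in Lemma 8 we use induction. We assume that up to time $t$ the moduli in (\ref{b1}) are correct within a factor $2$, that $w_2(r)\le r^{-3/2}$, and that $|X_2|\le10^{-2}$. At a time $r\in[t_1,t]$ we then have
$$
w\asymp|U_0|+\frac1r,\qquad |U_1|\asymp|V_1|\asymp\frac1{|\eps|^{-3}+r},\qquad |U_0|,|V_0|\gg r^{-2}.
$$
Summation gives
\begin{equation}\label{sums}
\sum_{t_1}^t\big(w^2+w_2+|\eps U_0|\big)\ll|\eps|^{1/2},\qquad
\sum_{t_1}^t|U_0|w\ll\gamma|\eps|,\qquad
\sum_{t_1}^t\frac{|v_0|^4}{w_1}\ll\gamma .
\end{equation}
Thus the additive terms in (\ref{norm}) change $P_1,Q_1$ only by a total factor $1+O(\gamma)$. For $P_0,Q_0$ their relative size is $O(r^{-4})$. The formula for $X_0$ follows from the first sum.

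The sum of $|u_0|$ is not small, but $u_0$ oscillates. Let $H$ be admissible for block $0$, and put $\Theta=U_0\langle H\rangle(Y_0)$. Then $\Theta^+-\Theta=(e^{i\eps}-1)\Theta+O(|U_0|w)$. Hence
$$
\sum_{t_1}^t\Theta\ll|\eps|^{-1}\Big(\max|U_0|+\sum_{t_1}^t|U_0|w\Big)\ll\gamma .
$$
Lemma 5 and (\ref{sums}) now give $\sum_{t_1}^tU_0H\ll\gamma$. In particular the sums of $u_0$, of $u_0h_1$ and of $u_0X_0^{n_0}g_1$ are $O(\gamma)$. The last of these shows that $Y_0(t)=Y_0(t_1)+O(\gamma)$, which gives the formula for $X_1$.

By Lemma 5, applied to each of the two tuned blocks, we may replace $v_0,u_1,v_1,u_1h_2$ in sums by $V_0,U_1,V_1,U_1\Gamma(Y_1)$, with an error $O(\gamma)$. Here $\Gamma$ refers to the link of block $1$. So (\ref{norm}) gives, up to factors $1+O(\gamma)$ and with all sums taken from $t_1$ to $t$,
$$
V_1(t)=V_1(t_1)e^{-\sum V_1},\qquad U_1(t)=U_1(t_1)e^{-\sum U_1-\frac34\sum V_1},
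$$
$$
V_0(t)=V_0(t_1)e^{-\sum V_0-2\sum V_1},\qquad |U_0(t)|=\big|U_0(t_1)e^{-\frac34\sum V_0-2\sum V_1}\big| .
$$
Using (\ref{init}), apply Lemma 6 successively with the following data, where $N$ is given up to a factor $1+O(\gamma)$:
$$
\begin{array}{c|ccc}
W&V_1&U_1&V_0\\ \hline
\Phi&|\eps|^3q&|\eps|^3p\,\ell^{-3/4}&t_1^{-1}\ell^{-2}\\
N&\ell&\mathfrak{m}&t/(t_1\ell)
\end{array}
$$
In each case the condition $1+\sum|\Phi|\ll|N|$ follows from the orders of $|\ell|$ and $|\mathfrak{m}|$. This proves (\ref{b1}). Adding the formulas for $\sum V_0$ and $\sum V_1$, we also get
\begin{equation}\label{b3}
E(t_1,t)\ll\gamma .
\end{equation}

We turn to block $2$. Since $4\tau\mathfrak{m}'/\mathfrak{m}\to1$, condition (L3) gives ${\rm Re}\,(U_1\Gamma(Y_1))\ge4/t$ once $\tau$ exceeds a constant. The earlier times contribute $O(1)$ to the sum of $U_1\Gamma(Y_1)$. So the product of the exponential factors of block $2$ from $s$ to $t$ is
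$$
\exp\Big(-\sum_s^t\big(2V_0+U_1\Gamma(Y_1)\big)+O(1)\Big)
\ll\Big(\frac st\Big)^2\Big(\frac{1+|\eps|^3s}{1+|\eps|^3t}\Big)^{2}\le\Big(\frac st\Big)^2 .
$$
The additive terms are $O(r^{-4})$. Hence $w_2\ll(\gamma t_1^{1/2}+t_1^{-1})t^{-2}\ll\gamma t^{-3/2}$.

Lemma 7 applies to block $1$ with $\delta=\gamma$. Together with (L2) it gives
\begin{equation}\label{b4}
|Y_1(t)-Y_{1*}|\le4|\mathfrak{m}^{-\kappa}|\,|Y_1(t_1)-Y_{1*}|+O(\gamma).
\end{equation}
By Lemma 3, $|\mathfrak{m}^{-\kappa}|\le2^{1.1}e^{\pi/5}<5$. Divide by $|X_1|^{n_1}$ and use (\ref{marg}), (\ref{small}). We get $|X_2(t)|\le20r_{j-1}+21r_{j+2}+O(\gamma)$. For large $M$ this proves (\ref{b2}) and completes the induction.

{\it Step 4. Conclusion.} Inequalities (\ref{ctrl}) follow from (\ref{marg}) for $t\le t_1$, and from (\ref{b1})--(\ref{b3}) for $t\ge t_1$. By (\ref{b1}), (\ref{b2}) and (\ref{b4}), at all sufficiently large times
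$$
|tV_1-1|+|4tU_1-1|+|Y_1-Y_{1*}|+t(w_2+w_0)\ll\gamma .
$$
Block $1$ is tuned with zero defect, and the constants of Lemma 8 for this block do not depend on $\mu_0$. So, if $M$ was chosen large enough, that lemma applies to block $1$ with $\delta\asymp\gamma$. It gives all the limits required for $(j+1)$-regularity. The new limits of $|X_0|,|X_1|$ differ from $\xi_0,\xi_1$ by $O(\sqrt\gamma)$. Hence they are less than $r_j,r_{j+1}$ respectively, and the second exceeds $\xi$. By (\ref{small}) the new limit of $|X_2|$ is less than $r_{j+2}$. This proves Lemma 9.

\section{Proof of Theorem 1: case $k=9$}

Fix a sequence ${\bf m}_0,{\bf m}_1,\dots$ which contains every non-zero vector of $\mathbb{Z}^9$, and in which ${\bf m}_j$ has a non-zero entry in block $j+2$. We shall find a connected open set $\Omega$ with compact closure $K$, a point $z_0\in\Omega$, parameters $\alpha_j\in{\cal A}$, closed balls ${\cal B}_j$ of ${\cal A}$ centred at $\alpha_j$, and times $T_0<T_1<\cdots$, subject to four conditions.

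(i) The set $K$ is $j$-regular for $\alpha_j$.

(ii) We have ${\cal B}_{j+1}\subset{\cal B}_j$, and $\alpha^{{\bf m}_j}\ne1$ on ${\cal B}_{j+1}$.

(iii) For $\alpha\in{\cal B}_0$ we have $F_\alpha(z_0)\in\Omega$.

(iv) For $\alpha\in{\cal B}_{j+1}$, $z\in K$ and $T_j\le t\le T_{j+1}$ we have
$$
\omega_t<\|F_\alpha^t(z)\|<200\,r_{j-1},\qquad |E(T_j,t)|<2^{-j}.
$$

Let us first see that these conditions give the theorem. Take $\alpha\in\bigcap_j{\cal B}_j$ and $F=F_\alpha$. By (ii) the multipliers are multiplicatively independent. By (iv), $F^t\to0$ uniformly on $\Omega$, and $\|F^t\|>\omega_t$ there for $t\ge T_0$. So $\Omega$ lies in a Fatou component ${\cal U}$. By normality and the identity theorem, $F^t\to0$ locally uniformly on ${\cal U}$. An endomorphism of projective space maps Fatou components onto Fatou components. By (iii) the set $F({\cal U})$ meets ${\cal U}$, so $F({\cal U})={\cal U}$.

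To begin the construction, take $\lambda_0\in\Lambda$ and a link $(\lambda_0,b_0,n_0)$ with $|Y_{0*}|<\frac12r_1(r_0/4)^{n_0}$. Put $d_0=1$, and choose $\alpha_0\in{\cal A}$ for which block $0$ is tuned with these data and zero defect. Take $\delta$ small and then $T$ large. Define $\Omega$ by the strict forms of the inequalities (\ref{hyp}), together with
$$
r_0/3<|X_0|<r_0/2,\qquad |X_2|<r_0/2 .
$$
In the coordinates $X_0,Y_0,X_2,U_0,V_0,u_1,v_1,u_2,v_2$ this is the product of an annulus and a convex set, so it is connected. On its closure $|X_1|\le r_1/2+O(\delta)$. Lemma 8 shows that $K$ is $0$-regular for $\alpha_0$, since a shift of time by $T$ does not affect the limits in the definition.

Let $z_0$ be the point with
$$
X_0=2r_0/5,\quad X_2=0,\quad Y_0=Y_{0*},\quad V_0=4U_0=1/T,\quad w_1=w_2=0 .
$$
By (\ref{norm}), one iteration leaves $|X_0|$ and $X_2$ unchanged, and makes the left-hand sides of (\ref{hyp}) of size $O(1/T)$. Hence $F_{\alpha_0}(z_0)\in\Omega$, and (iii) holds for a small ball ${\cal B}_0$.

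Now suppose that $\alpha_j$ has been found. Lemma 9 with ${\bf m}={\bf m}_j$ provides $\rho$ and $T^*$. Choose $T_j\ge T^*$, greater than the preceding times, such that $\omega_t<\rho$ for $t\ge T_j$. If $j\ge1$, then by the preceding step $\alpha_j$ lies in the interior of ${\cal B}_{j-1}$, satisfies $\alpha_j^{{\bf m}_{j-1}}\ne1$, and satisfies the inequalities of (iv) with index $j-1$ for all $t\ge T_{j-1}$. For $t\le T_j$ these are open conditions on $\alpha$, so they hold on a small ball ${\cal B}_j\subset{\cal B}_{j-1}$. Finally let $\alpha_{j+1}$ be a point $\alpha'$ given by Lemma 9 in the interior of ${\cal B}_j$. This finishes the construction, and with it the proof for $k=9$.

\section{Proof of Theorem 1: general case}

Let $k>9$. Adjoin to the map of Section 5 the coordinates
$$
y_l^+=\theta_l\big(y_l(1-v_0-v_1-v_2)+y_l^4\big),\qquad 1\le l\le k-9,
$$
where the $\theta_l\in\mathbb{T}$ are chosen so that all $k$ multipliers are multiplicatively independent. The terms of degree $4$ still have no common zero except the origin.

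Along the orbits starting in $K$ put $\pi(t)=\prod_{T_0\le r<t}|1-v_0-v_1-v_2|$. By (iv) we have $|E(T_0,t)|\le2$, so $\pi(t)\ll1/t$ uniformly on $K$. For $t\ge T_0$,
$$
|y_l^+|\le|y_l|\,|1-v_0-v_1-v_2|\,(1+2|y_l|^3).
$$
The series $\sum\pi(t)^3$ converges uniformly. So induction gives $|y_l(t)|\le2|y_l(T_0)|\pi(t)$, provided that $|y_l(T_0)|$ is small enough. This is the case when $y(0)$ lies in a small polydisc $\Delta$ centred at zero.

Thus the iterates tend to zero uniformly on the connected open set $\Omega\times\Delta$. This set contains both $(z_0,0)$ and its image, and the lower bound $\omega_t$ comes from the first nine coordinates. The argument of Section 5 now gives the invariant Fatou component. Theorem 1 follows for every $k\ge9$.

\end{document}
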